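\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\newcommand{\hs}{\hat\sigma}

\begin{document}

\title[Lifting of commuting operators]{Similarity to almost normal elements and lifting of commuting operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Let $\mathcal B$ be a separable commutative subalgebra of a unital $C^*$-algebra. We construct a path of invertible elements $s_t$ such that, for every $b\in\mathcal B$, the norm of $s_tbs_t^{-1}$ tends to the spectral radius of $b$ and its self-commutator tends to zero.

With this tool we obtain a Brown--Douglas--Fillmore theorem with no normality assumption. Let $T=(T_1,\ldots,T_d)$ be operators which commute modulo compacts, let $X$ be a polynomially convex compact set containing their joint essential spectrum, and let $N$ be a normal tuple whose spectrum and essential spectrum equal $X$. Then $T\oplus N$ is a compact perturbation of a commuting tuple if and only if a class $[T]\in\Ext(X)$ vanishes. For convex $X$ this always happens. For pairs it happens exactly when $\ind p(T_1,T_2)=0$ for all polynomials $p$ without zeros in $X$.

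We also prove that any almost commuting matrices become close to commuting ones after diagonal matrices are added as direct summands.
\end{abstract}

\section{Introduction}

By the formula of Rota \cite{Rota} and Murphy and West \cite{MW}, the spectral radius $r(x)$ of an element of a unital $C^*$-algebra equals $\inf\|sxs^{-1}\|$. Loring and Shulman \cite{LS} proved a version for finite commuting families, relative to an ideal. We show (Theorem \ref{sim}) that similarity does much more than reduce norms. For a separable commutative subalgebra $\mathcal B$ there is one path of invertible elements $s_t$ with
$$\|s_tbs_t^{-1}\|\to r(b),\qquad \|[(s_tas_t^{-1})^*,\,s_tbs_t^{-1}]\|\to0\qquad(a,b\in\mathcal B).$$
Thus every commuting family is asymptotically similar to a normal one.

In \cite{LS} the spectral radius formula was applied to Olsen's question \cite{Olsen}, which asks for a compact perturbation of $T$ attaining the essential norm of $p(T)$. In several variables a more basic lifting problem comes first:

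\medskip

{\it if operators $T_1,\ldots,T_d$ commute modulo compacts, are there compact $K_i$ such that the operators $T_i+K_i$ commute?}

\medskip

\noindent The closest earlier results are the following.

\medskip

1) In general the answer is negative, because of index obstructions (Berg and Olsen \cite{BO}; see also Remark \ref{example}).

2) Essentially normal tuples with essential spectrum $X$ are classified by the group $\Ext(X)$ of Brown, Douglas and Fillmore \cite{BDF}. Such a tuple lifts to a normal one exactly when its class is zero. See \cite{ES} for more recent work.

3) For a single operator, West \cite{West} and Stampfli \cite{Stampfli} showed how far the spectrum can be reduced by a compact perturbation. For commuting tuples, Levy \cite{Levy} defined $K$-homology invariants, and Gelca \cite{Gelca} showed that index zero does not guarantee an invertible commuting compact perturbation.

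4) Almost commuting matrices may be far from commuting ones \cite{Choi}, \cite{EL}. For two Hermitian matrices, Davidson \cite{Davidson} proved that they are close to commuting ones after a commuting Hermitian pair is added, and Lin \cite{Lin} proved that no summand is needed.

\medskip

As far as we know, there has been no general sufficient condition for lifting without some normality assumption. We solve the problem completely up to a normal direct summand. Let $X\subset\mathbb C^d$ be any polynomially convex compact set containing the joint essential spectrum of $T$, and let $N$ be a normal tuple with spectrum and essential spectrum $X$. We attach to $T$ a class $[T]\in\Ext(X)$ and prove (Theorem \ref{main}) that
$$T\oplus N\text{ is a compact perturbation of a commuting tuple}\iff[T]=0.$$
So non-normality creates no new obstruction. If $X$ is convex there is no obstruction at all, and for $d=2$ the class is determined by Fredholm indices of polynomials in $T$ (Corollaries \ref{convex} and \ref{pairs}). The commuting tuple can be chosen with spectrum in $X$. This gives stable several-variable versions of the theorems of West and Stampfli, and of the results of \cite{LS} on Olsen's question (Theorem \ref{olsen}). We do not determine when $T$ itself lifts, except through these criteria when $T$ absorbs $N$.

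The last section treats matrices. For any number of almost commuting contractions, not assumed normal, one can add diagonal summands so that the result is close to commuting contractions, with constants independent of the dimension (Theorem \ref{matrices}). It also follows from our arguments that the universal $C^*$-algebra of $d$ commuting contractions has the lifting property.

Some ideas used below are borrowed. For matrices, the differential equation in Lemma \ref{flow} is the gradient flow of the norm square of the moment map \cite{Ness}, a double bracket flow in the sense of \cite{Brockett}. It is a continuous relative of the Aluthge iteration, which also computes the spectral radius \cite{Yamazaki}. Our estimate for it imitates Bernstein's method and Donaldson's use of the maximum principle \cite{Donaldson}. Lemma \ref{model} is a variant of Rota's model. Removing an off-diagonal entry by similarity is standard in \cite{AFHV}, quasicentral approximate units are used as in \cite{LS2}, and Lemma \ref{telescope} is a telescoping argument in the spirit of \cite{Voiculescu}.

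\section{Similarity to almost normal elements}

\begin{theorem}\label{sim}
Let $A$ be a unital $C^*$-algebra and $\mathcal B\ni1$ a separable closed commutative subalgebra. There is a norm continuous path $(s_t)_{t\ge0}$ of invertible elements of $A$, with $s_0=1$, such that the elements $b_t=s_tbs_t^{-1}$ satisfy
$$\|b_t\|\le\|b\|,\qquad\lim_{t\to\infty}\|b_t\|=r(b),\qquad\lim_{t\to\infty}\|[a_t^*,b_t]\|=0$$
for all $a,b\in\mathcal B$. If the elements of $\mathcal B$ are normal modulo a closed ideal $I$, then $s_t\in1+I$.
\end{theorem}

We prove it in a universal form. For a separable commutative unital Banach algebra $\mathcal B$, let $C^*(\mathcal B)$ be the universal unital $C^*$-algebra generated by a unital contractive homomorphic image of $\mathcal B$. We use the same letter for an element of $\mathcal B$ and its image. Let $J$ be the closed commutator ideal of $C^*(\mathcal B)$. Then $C^*(\mathcal B)/J$ is the algebra of continuous functions on the Gelfand spectrum of $\mathcal B$.

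\begin{theorem}\label{universal}
There are a norm continuous path of invertible elements $s_t\in1+J$, with $s_0=1$, and unital $*$-endomorphisms $\Phi_t$ of $C^*(\mathcal B)$ such that
$$\Phi_t(b)=s_tbs_t^{-1}\quad(b\in\mathcal B),\qquad\lim_{t\to\infty}\Phi_t(a)=0\quad(a\in J).$$
In particular, the $C^*$-algebra $J$ is contractible.
\end{theorem}

Both theorems rest on the next lemma.

\begin{lemma}\label{flow}
Let $x$ be an element of a unital $C^*$-algebra $A$. The equation
$$s'=\mu s,\quad s(0)=1,\qquad\text{where } y=sxs^{-1},\quad\mu=y^*y-yy^*,$$
has a solution $s(t)$, $t\ge0$, in the invertible elements of $A$. For every $b$ commuting with $x$ and every $t>0$,
$$\|s(t)bs(t)^{-1}\|\le\|b\|,\qquad\|\mu(t)\|\le\frac{\|x\|}{\sqrt{2t}}.$$
Moreover $s(t)-1$ lies in the closed ideal generated by $[x^*,x]$.
\end{lemma}

\begin{proof}
Consider the solution on its maximal interval, and put
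$$L_t(a)=-[y,[y^*,a]]-[y^*,[y,a]].$$
If $y=h+ik$ with $h,k$ self-adjoint, then $L_t=-2(\ad_h^2+\ad_k^2)$. For $\tau>0$ the map $\exp(-\tau\ad_h^2)$ is a Gaussian average of the automorphisms $a\mapsto e^{irh}ae^{-irh}$. By the Lie product formula, the propagator $\mathcal P_{t,r}$ ($t\ge r$) of the linear equation
\begin{equation}\label{heat}a'=L_ta\end{equation}
is a norm limit of products of such maps. So it is a unital positive contraction.

Let $b$ commute with $x$. Then $c=sbs^{-1}$ commutes with $y$, and the Jacobi identity gives
$$c'=[\mu,c]=[y^*,[y,c]]-[y,[y^*,c]]=L_tc.$$
Hence $\|c\|\le\|b\|$. In particular $y$ solves (\ref{heat}) and $\|y\|\le\|x\|$. Therefore $\mu$ is bounded, $s$ and $s^{-1}$ are bounded on finite intervals, and the solution exists for all $t\ge 0$.

Since $y'=[\mu,y]$ and $(y^*)'=[y^*,\mu]$, we have
$$\mu'=[[y^*,\mu],y]+[y^*,[\mu,y]]=L_t\mu.$$
By the Leibniz rule, every solution $a$ of (\ref{heat}) satisfies
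$$(a^*a)'-L_t(a^*a)=-2\gamma(a),\qquad\gamma(a)=[y^*,a]^*[y^*,a]+[y,a]^*[y,a]\ge0.$$
Note that $\gamma(y)=\mu^2$. So for $g=y^*y+2t\mu^2$ we get
$$g'-L_tg=-2\mu^2+2\mu^2-4t\gamma(\mu)\le0.$$
Duhamel's formula and positivity of the propagator now give
$$2t\mu^2\le g(t)\le\mathcal P_{t,0}(x^*x)\le\|x\|^2.$$

Modulo the ideal generated by $[x^*,x]$, the constant $1$ solves the equation for $s$. The last assertion follows by uniqueness of solutions.
\end{proof}

\noindent{\it Proof of Theorem \ref{universal}}.
For $x\in\mathcal B$ let $s^x(t)\in C^*(\mathcal B)$ be given by Lemma \ref{flow}. The homomorphism $b\mapsto s^x(t)bs^x(t)^{-1}$ is contractive on $\mathcal B$. It therefore extends to a $*$-endomorphism $\phi^x_t$ of $C^*(\mathcal B)$, point-norm continuous in $t$.

Let $J_x$ be the closed ideal generated by $[x^*,x]$. The elements $a$ with $\phi_t^x(a)\to0$ form a closed ideal, so by Lemma \ref{flow}
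\begin{equation}\label{kill}\lim_{t\to\infty}\phi^x_t(a)=0\qquad(a\in J_x).\end{equation}
By Fuglede's theorem, $x$ is central modulo $J_x$. Hence $\phi^v_t(x)-x\in J_x$ for every $v\in\mathcal B$, and
\begin{equation}\label{keep}\phi_t^v(J_x)\subset J_x.\end{equation}

Let $(x_n)$ be a dense sequence in $\mathcal B$ in which every term is repeated infinitely often. By centrality, the elements $[x_n^*,x_n]$ generate $J$ as a closed ideal. Put $\Phi_0=\mathrm{id}$, and suppose that $\Phi_{n-1}$ is a composition of maps $\phi^v_t$. By (\ref{keep}) and (\ref{kill}) there is $\tau_n$ with
$$\|\phi^{x_n}_{\tau_n}\Phi_{n-1}([x_n^*,x_n])\|\le1/n.$$
Define $\Phi_{n-1+\theta}=\phi^{x_n}_{\theta\tau_n}\circ\Phi_{n-1}$ for $0\le\theta\le1$. As $*$-homomorphisms are contractive, $\|\Phi_t([x_n^*,x_n])\|\le1/n$ for all $t\ge n$. Thus $\Phi_t\to0$ on the generators of $J$, and hence on $J$.

Finally, if $\Phi(b)=sbs^{-1}$ on $\mathcal B$ with $s\in1+J$, then $\phi^x_t\circ\Phi$ is implemented on $\mathcal B$ by $\phi^x_t(s)s^x(t)\in1+J$. This defines the path $s_t$ inductively. Since $\Phi_t(J)\subset J$, the maps $\Phi_t$ give a homotopy from the identity of $J$ to zero.
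\qed

\medskip

\noindent{\it Proof of Theorem \ref{sim}}.
Take the image of the path from Theorem \ref{universal} under the natural map $C^*(\mathcal B)\to A$. Then $\|b_t\|\le\|b\|$, and $[a_t^*,b_t]\to0$ because $[a^*,b]\in J$. Also
$$r(b)\le\liminf\|b_t\|\le\limsup\|\Phi_t(b)\|\le\|b+J\|=r(b).$$
If $\mathcal B$ is normal modulo $I$, then $J$ is mapped into $I$.
\qed

\medskip

For $\mathcal B=\ell^1(\mathbb N_0^d)$, the algebra $C^*(\mathcal B)$ is the universal $C^*$-algebra of $d$ commuting contractions. So the estimates are uniform.

\begin{cor}\label{uniform}
For all $d$ and $\epsilon>0$ there is $\kappa$ with the following property. If $x_1,\ldots,x_d$ are commuting contractions in a unital $C^*$-algebra, then there is $s$ with $\|s\|,\|s^{-1}\|\le\kappa$ such that $y_i=sx_is^{-1}$ are contractions and $\|[y_i^*,y_j]\|\le\epsilon$ for all $i,j$.
\end{cor}

For $d=1$, integrating the bound on $\mu$ in Lemma \ref{flow} shows that one can take $\kappa=e^{1/\epsilon}$.

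\section{Lifting of commuting operators}

Operators act on separable infinite-dimensional Hilbert spaces. We write $\dot T$ for the image of $T$ in the Calkin algebra, $\|T\|_e$ and $r_e(T)$ for its norm and spectral radius, and $T\equiv T'$ if $T-T'$ is compact. A tuple has $d$ entries, and operations on tuples are entrywise. A tuple $T$ is \emph{essentially commuting} if the $\dot T_i$ commute, and \emph{essentially normal} if in addition they are normal.

For a commuting tuple $x$ in a unital Banach algebra, let $\hs(x)$ be its joint spectrum in the closed unital algebra it generates. This set is polynomially convex, and $r(p(x))=\max_{\hs(x)}|p|$ for every polynomial $p$. For operators it is the polynomial hull of the Taylor spectrum. Put $\hs_e(T)=\hs(\dot T)$.

Throughout this section $X\subset\mathbb C^d$ is a nonempty polynomially convex compact set, $\|p\|_X=\max_X|p|$, and $N$ is a commuting normal tuple whose spectrum and essential spectrum equal $X$. By \cite{BDF}, essentially normal tuples $M$ with essential spectrum $X$, taken up to unitary equivalence modulo compacts, form a group $\Ext(X)$ under direct sum. Its zero is $[N]$, and it is a homotopy invariant functor of $X$.

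\begin{theorem}\label{main}
Let $T$ be an essentially commuting tuple with $\hs_e(T)\subset X$. There is a unique class $[T]\in\Ext(X)$ such that, for every essentially normal tuple $M$ with essential spectrum $X$, the following are equivalent:
\begin{itemize}
\item[(i)] $T\oplus M$ is a compact perturbation of a commuting tuple;
\item[(ii)] $T\oplus M\equiv D$ for a commuting tuple $D$ with $\hs(D)=X$;
\item[(iii)] $[T]+[M]=0$.
\end{itemize}
The class $[T]$ is additive under direct sums, is zero for commuting $T$, and is the usual class for essentially normal $T$. In particular, $T\oplus N$ is a compact perturbation of a commuting tuple if and only if $[T]=0$.
\end{theorem}

The proof takes three lemmas. The first places $T$ in the corner of a commuting tuple which is triangular modulo compacts.

\begin{lemma}\label{model}
Let $T$ act on $H$ and be as in Theorem \ref{main}. There is a commuting tuple $D$ on a space $H\oplus H'$ such that $\hs(D)\subset X$ and
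$$D_i\equiv\begin{pmatrix}T_i&0\\B_i&C_i\end{pmatrix},\qquad i=1,\ldots,d.$$
\end{lemma}

\begin{proof}
Let $p_1,p_2,\ldots$ be the polynomials with coefficients in $\mathbb Q+i\mathbb Q$ and $\|p_j\|_X<1$. By polynomial convexity, $X=\{\lambda:|p_j(\lambda)|\le1\text{ for all }j\}$. Since $r(p_j(\dot T))<1$, there are $c_j\ge1$ with
$$\sum_{n\ge1}\|p_j(\dot T)^n\|^2\le2^{-j}c_j^2.$$
For a finitely supported multi-index $\alpha$, put $w_\alpha=\prod_{j:\,\alpha_j>0}c_j$. Let $\mathcal F$ be the Hilbert space completion of $\mathbb C[y_1,y_2,\ldots]$ in which the vectors $e_\alpha=y^\alpha/w_\alpha$ are orthonormal. Multiplication by $y_j^n$ has norm at most $c_j$ for every $n$.

Let $\mathcal N$ be the closure of the kernel of the surjection $\mathbb C[y_1,y_2,\ldots]\to\mathbb C[z_1,\ldots,z_d]$, $y_j\mapsto p_j$. Put $\mathcal L=\mathcal F/\mathcal N$, which we identify with $\mathcal N^\perp$. The polynomials in $z$ have dense image in $\mathcal L$. Each $z_i$ is a scalar multiple of some $p_j$, so multiplication by $z_i$ defines a bounded operator $Z_i$ on $\mathcal L$. The tuple $Z$ commutes and every $p_j(Z)$ is power bounded. Hence $\hs(Z)\subset X$.

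Let $E$ be the homomorphism from $\mathbb C[y_1,y_2,\ldots]$ to the Calkin algebra with $E(y_j)=p_j(\dot T)$. We have
$$\sum_\alpha\|E(e_\alpha)\|^2\le\prod_j(1+2^{-j})<\infty.$$
So $E$ extends continuously to $\mathcal F$ and vanishes on $\mathcal N$. On $\mathcal L$ it satisfies $E(Z_if)=\dot T_iE(f)$, and $E(f_0)=1$, where $f_0$ is the image of the constant polynomial $1$.

Choose lifts $L_\alpha$ of $E(e_\alpha)$ with $\|L_\alpha\|\le2\|E(e_\alpha)\|$, and define $\Gamma:\mathcal L\otimes H\to H$ by
$$\Gamma(f\otimes\xi)=\sum_\alpha\langle f,e_\alpha\rangle L_\alpha\xi.$$
The series converges in operator norm. For fixed $f$, the operator $\xi\mapsto\Gamma(f\otimes\xi)$ is a lift of $E(f)$.

Let $Y_i=\Gamma(Z_i\otimes1)-T_i\Gamma$. For each $f$ the operator $\xi\mapsto Y_i(f\otimes\xi)$ is compact. Also $Y_i$ lies in the closed span of the operators $\langle\cdot,g\rangle\otimes L$ with $g\in\mathcal L$ and $L\in B(H)$. So $Y_i(P_n\otimes1)\to Y_i$ in norm when finite rank projections $P_n$ increase to $1$. Therefore $Y_i$ is compact.

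After a compact change of $\Gamma$ we may assume that $\Gamma(f_0\otimes\xi)=\xi$. Then $\Gamma$ is onto, and $\eta\mapsto(\Gamma\eta,P_{\ker\Gamma}\,\eta)$ is an isomorphism of $\mathcal L\otimes H$ onto $H\oplus\ker\Gamma$. It carries $Z\otimes1$ to a tuple of the required form. Adding $N$ to the second summand ensures that $H'$ is infinite-dimensional.
\end{proof}

The second lemma converts relations that hold asymptotically along a similarity orbit into relations that hold modulo compacts.

\begin{lemma}\label{glue}
Let $D$ be a commuting tuple on $H$, let $(S_t)_{t\ge0}$ be a norm continuous path of invertible operators with $S_0=1$, and put $E_t=S_tDS_t^{-1}$. Suppose that for some $c$,
$$\|p(E_t)\|_e\le c\|p(D)\|\quad\text{for all $t$ and all polynomials $p$.}$$
Let $w_1,\ldots,w_m$ be noncommutative $*$-polynomials with coefficients in $B(H)$ such that $\|w_j(E_t)\|_e\to0$ as $t\to\infty$. Then there is a commuting tuple $\tilde D$ such that $\hs(\tilde D)\subset\hs(D)$ and all $w_j(\tilde D)$ are compact.
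\end{lemma}

\begin{proof}
We first record an estimate. Let $\mathcal E\subset B(H)$ be a separable unital $C^*$-algebra containing $K(H)$, and let $(u_n)$ be an approximate unit of $K(H)$ which is quasicentral in $\mathcal E$. In $\ell^\infty(\mathcal E)/c_0(\mathcal E)$, the element $v=(1-u_n)$ commutes with $\mathcal E$ and annihilates $K(H)$. So there is a $*$-homomorphism $\Theta$ from $C([0,1],\mathcal E)$ to this quotient which fixes $\mathcal E$ and sends the coordinate function to $v$. It vanishes on $C_0((0,1],K(H))$. Hence
\begin{equation}\label{qc}\|\Theta(f)\|\le\max\Big\{\|f(0)\|,\ \sup_\theta\|f(\theta)\|_e\Big\}.\end{equation}

Choose $0=t_0<t_1<\ldots\to\infty$ such that $\Delta_k=S_{t_{k+1}}S_{t_k}^{-1}-1$ satisfies $\|\Delta_k\|\le1/2$ and $\|\Delta_k\|\to0$. For $0\le\theta\le1$ put
$$E_{k,\theta}=(1+\theta\Delta_k)E_{t_k}(1+\theta\Delta_k)^{-1}.$$
Then $\|p(E_{k,\theta})\|_e\le3c\|p(D)\|$, and
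$$\epsilon_k:=\max_j\ \sup_{l\ge k,\ \theta}\|w_j(E_{l,\theta})\|_e\to0.$$

We construct tuples $D^{(k)}\equiv E_{t_k}$, each similar to $D^{(0)}=D$, together with a growing finite list of conditions. A condition is a pair $(w,\beta)$, where $w$ is a $*$-polynomial with coefficients in $B(H)$ and $\beta>0$. It \emph{holds at stage $k$} if
$$\|w(D^{(k)})\|<\beta\quad\text{and}\quad\sup_{l\ge k,\ \theta}\|w(E_{l,\theta})\|_e<\beta.$$
Once $D^{(k)}$ is defined, we add to the list the following conditions, all of which hold at stage $k$:
\begin{itemize}
\item[(a)] if $k=0$, the pairs $(z_i,\beta)$ with $\beta$ large;
\item[(b)] the pairs $(w_j+K_{j,k},\ \epsilon_k+2^{-k})$, with suitable compact $K_{j,k}$;
\item[(c)] the pairs $(p^n,\ (r(p(D))+2^{-k})^n)$, where $p$ runs over the first $k$ polynomials with coefficients in $\mathbb Q+i\mathbb Q$, and $n$ is large.
\end{itemize}
In (b) we use $\|w_j(D^{(k)})\|_e\le\epsilon_k$. In (c) we use the similarity of $D^{(k)}$ to $D$ and the bound $\|p^n(E_{l,\theta})\|_e\le3c\|p^n(D)\|$.

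Suppose that all listed conditions hold at stage $k$. Take $\mathcal E$ containing $D^{(k)}$, $\Delta_k$ and all coefficients in the list, and put $R_n=1+(1-u_n)\Delta_k$. For a listed pair $(w,\beta)$, apply (\ref{qc}) to
$$f(\theta)=w\big((1+\theta\Delta_k)D^{(k)}(1+\theta\Delta_k)^{-1}\big).$$
This gives $\limsup_n\|w(R_nD^{(k)}R_n^{-1})\|<\beta$. Also $R_n$ and $R_n^{-1}$ tend to $1$ $*$-strongly.

Put $D^{(k+1)}=R_nD^{(k)}R_n^{-1}$ with $n$ large. Then $D^{(k+1)}\equiv E_{t_{k+1}}$, and all listed conditions hold at stage $k+1$. We can also require that $D^{(k+1)}-D^{(k)}$ and its adjoint send the first $k$ vectors of a fixed dense sequence to vectors of norm less than $2^{-k}$.

By (a) the sequence $D^{(k)}$ is bounded, so it converges $*$-strongly to a tuple $\tilde D$. This tuple commutes, and $\|w(\tilde D)\|\le\beta$ for every listed pair. By (b), each $w_j(\tilde D)$ is compact. By (c), $r(p(\tilde D))\le r(p(D))$ for all $p$ with coefficients in $\mathbb Q+i\mathbb Q$, whence $\hs(\tilde D)\subset\hs(D)$.
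\end{proof}

The third lemma says that commuting summands cannot hide a class in $\Ext(X)$.

\begin{lemma}\label{cancel}
Let $M,M'$ be essentially normal tuples with essential spectrum $X$, and let $D,D'$ be commuting tuples with $\hs_e(D),\hs_e(D')\subset X$. If $M\oplus D$ and $M'\oplus D'$ are unitarily equivalent modulo compacts, then $[M]=[M']$.
\end{lemma}

\begin{proof}
Let $G=D\oplus D'\oplus N$, let $\mathcal B$ be the closed unital algebra generated by $G$, and put $X'=\hs(G)\supset X$.

We claim that each $\lambda\in X'\setminus X$ is isolated in $X'$. Choose $p$ with $|p(\lambda)|>\|p\|_X\ge r_e(p(G))$. Outside the disc of radius $r_e(p(G))$, the spectrum of $p(G)$ consists of isolated eigenvalues of finite multiplicity, and it coincides there with the spectrum of $p(G)$ in $\mathcal B$. So the Riesz idempotent $e$ of $p(G)$ at $p(\lambda)$ has finite rank and belongs to $\mathcal B$. The characters equal to $1$ at $e$ form a finite open subset of $X'$ containing $\lambda$. This proves the claim.

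Consequently, sending each point of $X'$ to a nearest point of $X$ is a retraction. Hence $\Ext(X)\to\Ext(X')$ is injective.

Let $\mathcal A=C^*(\mathcal B)$, and let $q:\mathcal A\to C(X')$ be the quotient map. We use the following standard facts \cite[\S\S15.8, 17.6, 17.9, 19.5]{Blackadar}. For a separable $C^*$-algebra, the group of invertible extensions by the compacts, modulo trivial extensions, is its $K$-homology group $K^1$. $K$-homology is homotopy invariant and has a six-term exact sequence for every quotient map with a completely positive contractive section. By the Choi--Effros theorem, $q$ has such a section.

The kernel of $q$ is contractible by Theorem \ref{universal}. Therefore
$$q^*:\Ext(X')=K^1(C(X'))\to K^1(\mathcal A)$$
is an isomorphism. The tuples $D$ and $D'$ define representations of $\mathcal A$, that is, trivial extensions. So the hypothesis gives $q^*[M]=q^*[M']$, and the lemma follows.
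\end{proof}

\noindent{\it Proof of Theorem \ref{main}}.
We first find one essentially normal tuple satisfying (ii). Let $D$ be given by Lemma \ref{model}. The tuple $\dot C$ commutes. Apply Theorem \ref{sim} to the closed unital algebra it generates in the Calkin algebra. Lift the resulting path to a norm continuous path of invertible operators $s_t$ on $H'$ with $s_0=1$. Put
$$\lambda_t=(1+t)\|s_t\|,\qquad S_t=\lambda_t1_H\oplus s_t,\qquad E_t=S_tDS_t^{-1}.$$
For a polynomial $p$, let $B_p$ be the lower left entry of $p(D)$. Then
$$p(E_t)\equiv\begin{pmatrix}p(T)&0\\\lambda_t^{-1}s_tB_p&s_tp(C)s_t^{-1}\end{pmatrix}.$$
Since $\|s_tp(C)s_t^{-1}\|_e\le\|p(C)\|_e$, we have $\|p(E_t)\|_e\le2\|p(D)\|$. As $t\to\infty$, the lower left entry tends to zero. So do the essential norms of the commutators $[(s_tC_is_t^{-1})^*,s_tC_js_t^{-1}]$.

Let $P$ be the projection onto $H$. Lemma \ref{glue} applies to the $*$-polynomials
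$$Pz_i-(T_i\oplus0),\qquad z_iP-(T_i\oplus0),\qquad[z_i^*,z_j](1-P).$$
It gives a commuting tuple $\tilde D$ with $\hs(\tilde D)\subset X$ and $\tilde D\equiv T\oplus\tilde M$, where $\tilde M$ is essentially normal. The essential spectrum of $\tilde M$ lies in $\hs(\tilde D)\subset X$. Put $M_0=\tilde M\oplus N$ and $D_0=\tilde D\oplus N$. Then $M_0$ has essential spectrum $X$, $\hs(D_0)=X$, and $T\oplus M_0\equiv D_0$.

Define $[T]=-[M_0]$. If (iii) holds, then $M$ is unitarily equivalent to $M_0$ modulo compacts, which gives (ii). Clearly (ii) implies (i). Suppose that $T\oplus M\equiv D_1$ with $D_1$ commuting. Then $\hs_e(D_1)\subset X$. The tuples $M\oplus D_0$ and $M_0\oplus D_1$ are both unitarily equivalent to $T\oplus M\oplus M_0$ modulo compacts. Lemma \ref{cancel} gives $[M]=[M_0]$, which is (iii).

Uniqueness and additivity of $[T]$ follow from the equivalence of (i) and (iii). For commuting $T$, condition (i) holds with $M=N$. For essentially normal $T$, it holds when $M$ represents the inverse of the usual class of $T$.
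\qed

\begin{cor}\label{classification}
Let $T,T'$ be essentially commuting tuples with $\hs_e(T),\hs_e(T')\subset X$. Then $[T]=[T']$ if and only if $T\oplus D$ and $T'\oplus D'$ are unitarily equivalent modulo compacts for some commuting tuples $D,D'$ with $\hs(D),\hs(D')\subset X$.
\end{cor}

\begin{proof}
If $[T]=[T']$, choose $M$ with $[M]=-[T]$, and then $D\equiv T'\oplus M$ and $D'\equiv T\oplus M$ as in (ii). The converse follows from additivity.
\end{proof}

\subsection{Special cases}

Convex compact sets are polynomially convex, and $\Ext(X)=0$ for contractible $X$. So Theorem \ref{main} gives the following.

\begin{cor}\label{convex}
Let $T$ be essentially commuting with $\hs_e(T)\subset X$. If $X$ is contractible, for example convex, then $T\oplus N$ is a compact perturbation of a commuting tuple $D$ with $\hs(D)=X$.
\end{cor}

The case $X=\{0\}$ is a several-variable form of West's decomposition.

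\begin{cor}
If $T_1,\ldots,T_d$ commute modulo compacts and $r_e(T_i)=0$ for all $i$, then the operators $T_i\oplus0$ are compact perturbations of commuting quasinilpotent operators.
\end{cor}

For pairs, the criterion has the same form as the classical one for a single essentially normal operator.

\begin{cor}\label{pairs}
Let $T=(T_1,T_2)$ be essentially commuting with $\hs_e(T)\subset X$. Then $T\oplus N$ is a compact perturbation of a commuting pair if and only if $\ind p(T_1,T_2)=0$ for every polynomial $p$ without zeros in $X$.
\end{cor}

\begin{proof}
Take $M$ and $D$ as in Theorem \ref{main}(ii). If $p$ has no zeros in $X$, then $p(D)$ is invertible. So $p(T)$ is Fredholm and $\ind p(T)=-\ind p(M)$. It remains to check that the numbers $\ind p(M)$ determine $[M]$.

A polynomially convex compact set in $\mathbb C^2$ has $\check H^k(X,\mathbb Z)=0$ for $k\ge2$ \cite[\S2.3]{Stout}. By the Atiyah--Hirzebruch spectral sequence, $K^1(X)=\check H^1(X,\mathbb Z)$ and $K^0(X)=C(X,\mathbb Z)$. The latter group is free. By the universal coefficient theorem \cite[\S23.1]{Blackadar}, the index map $\Ext(X)\to\mathrm{Hom}(K^1(X),\mathbb Z)$ is therefore injective.

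By the Arens--Royden theorem \cite[Chapter III]{Gamelin}, every class in $\check H^1(X,\mathbb Z)$ is represented by an invertible element of the uniform closure of the polynomials on $X$. Hence it is represented by a polynomial without zeros in $X$.
\end{proof}

\begin{remark}\label{example}
The summand $N$ cannot be removed from Corollary \ref{convex}. Let $S$ be the unilateral shift and $T=(S,S^*)$. Then $\hs_e(T)=\{(z,\bar z):|z|=1\}$, and the polynomial $z_1$ has no zeros in this set. Since $\ind S\ne0$, Corollary \ref{pairs} shows that no compact perturbation of $T$ commutes.
\end{remark}

\subsection{Olsen's question in several variables}

\begin{theorem}\label{olsen}
Let $T$ be essentially commuting and $X=\hs_e(T)$. Suppose that $[T]=0$, which is the case if $T$ commutes. Then there are commuting tuples $D^{(n)}\equiv T\oplus N$ such that
$$\|p(D^{(n)})\|\to\|p(T)\|_e\quad\text{for every polynomial }p.$$
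If $r_e(p_j(T))<\|p_j(T)\|_e$ for $j=1,\ldots,m$, then there is a commuting tuple $D\equiv T\oplus N$ with $\|p_j(D)\|=\|p_j(T)\|_e$ for all $j$.
\end{theorem}

\begin{proof}
Theorem \ref{main} gives a commuting tuple $D_0\equiv T\oplus N$ with $\hs(D_0)=X$. For every $p$,
$$r(p(D_0))=\|p\|_X=r_e(p(T))\le\|p(T)\|_e=\|p(D_0)\|_e.$$
By \cite[Theorem 1]{LS}, for commuting operators $a_1,\ldots,a_m$ and $\epsilon>0$ there is an invertible $s\equiv1$ with
$$\|sa_js^{-1}\|\le\max\{r(a_j),\|a_j\|_e\}+\epsilon\quad\text{for all }j,$$
and one can take $\epsilon=0$ if $r(a_j)<\|a_j\|_e$ for all $j$. With $a_j=p_j(D_0)$ and $D=sD_0s^{-1}$, this proves the second assertion.

For the first, let $p_1,p_2,\ldots$ list the polynomials with coefficients in $\mathbb Q+i\mathbb Q$, and take $m=n$ and $\epsilon=1/n$. The resulting tuples $D^{(n)}$ have the required property for each $p_j$. In particular they are bounded, so the property extends to all $p$ by approximating coefficients.
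\end{proof}

\section{Almost commuting matrices}

\begin{theorem}\label{matrices}
For all $d$ and $\epsilon>0$ there are $\delta>0$ and $m$ with the following property. If $A_1,\ldots,A_d$ are $n\times n$ contractions with $\|[A_i,A_j]\|\le\delta$, then there are diagonal contractions $\Lambda_i$ of size at most $mn$, and commuting contractions $B_i$, such that
$$\|A_i\oplus\Lambda_i-B_i\|\le\epsilon,\qquad i=1,\ldots,d.$$
\end{theorem}

By \cite{Choi}, the diagonal summands cannot be omitted even for $d=2$.

Let us call a tuple $A$ an \emph{$\epsilon$-summand} of a tuple $C$ if there is an isometry $W$ with $\|C_iW-WA_i\|\le\epsilon$ and $\|C_i^*W-WA_i^*\|\le\epsilon$ for all $i$.

\begin{lemma}\label{dilate}
For all $d$ and $\epsilon>0$ there are $\delta>0$ and $m$ such that the following holds. Every tuple $A$ of contractions in a unital $C^*$-algebra $\mathcal E$ with $\|[A_i,A_j]\|\le\delta$ is an $\epsilon$-summand of a tuple of commuting contractions in $M_m(\mathcal E)$, with $W\in M_{m,1}(\mathcal E)$.
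\end{lemma}

\begin{proof}
Fix $0<r<1$, $\lambda>1$ and $L\in\mathbb N$. Let $m\le(L+1)^d$ be the number of monomials of degree at most $L$. Regard them as an orthonormal basis, and let $Z_i\in M_m$ be multiplication by $z_i$, truncated at degree $L$. These are commuting contractions.

Consider the row $\Gamma=(r^{|\alpha|}A_1^{\alpha_1}\cdots A_d^{\alpha_d})_{|\alpha|\le L}$. Then $\Gamma\Gamma^*\ge1$ and
$$\|\Gamma Z_i-rA_i\Gamma\|\le\eta:=\sqrt m\,\max\{L\delta,r^{L+1}\}.$$
Put $W=\Gamma^*(\Gamma\Gamma^*)^{-1/2}$, $\Gamma^\dagger=\Gamma^*(\Gamma\Gamma^*)^{-1}$ and $P=1-WW^*$. Then $W$ is an isometry, $\|\Gamma^\dagger\|\le1$, $\Gamma\Gamma^\dagger=1$ and $\Gamma P=0$. The element $G=\lambda W\Gamma+P$ has inverse $\lambda^{-1}\Gamma^\dagger W^*+P$, and
$$GZ_iG^{-1}=W\Gamma Z_i\Gamma^\dagger W^*+\lambda W\Gamma Z_iP+\lambda^{-1}PZ_i\Gamma^\dagger W^*+PZ_iP.$$
So the commuting elements $GZ_iG^{-1}$ are within
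$$\epsilon'=(1-r)+\eta+\lambda\eta+\lambda^{-1}$$
of the contractions $WA_iW^*+PZ_iP$. Choose $r$ and $\lambda$, then $L$, and then $\delta$, so that $\epsilon'\le\epsilon/2$. The elements $(1+\epsilon/2)^{-1}GZ_iG^{-1}$ have the required properties.
\end{proof}

The corresponding statement for almost normal tuples is well known. We include a proof.

\begin{lemma}\label{normal}
For all $d$ and $\epsilon>0$ there are $\delta>0$ and $m$ such that every tuple $Y$ of commuting $n\times n$ contractions with $\|[Y_i^*,Y_j]\|\le\delta$ is an $\epsilon$-summand of a tuple of diagonal $mn\times mn$ contractions.
\end{lemma}

\begin{proof}
Choose a partition of unity $g_1,\ldots,g_m$ on the closed polydisc, with $g_l$ supported within $\epsilon/2$ of a point $\zeta_l$ of the polydisc. Let $\Lambda_i=\bigoplus_l\zeta_{l,i}1$.

If no $\delta$ works, a sequence of counterexamples defines a normal tuple $y$ in $\prod M_{n_k}/\bigoplus M_{n_k}$. The column $W=(g_l(y)^{1/2})_l$ is an isometry, and $\|\Lambda_iW-Wy_i\|$ and $\|\Lambda_i^*W-Wy_i^*\|$ are at most $\epsilon/2$. By polar decomposition, $W$ lifts to a sequence of isometries. Its late terms give a contradiction.
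\end{proof}

\begin{lemma}\label{telescope}
Let $A$ and $C$ be tuples of contractive matrices, with $A$ an $\epsilon$-summand of $C$. Let $k\ge1/\epsilon$ and $\tilde C=\bigoplus_{j=1}^k(1-j/k)C$. Then $A\oplus\tilde C$ is within $5\epsilon$ of a tuple unitarily equivalent to $\tilde C\oplus0$.
\end{lemma}

\begin{proof}
Up to unitary equivalence, $C$ is within $2\epsilon$ of $A\oplus A'$, where $A'$ is the compression of $C$ to the kernel of $W^*$. Put $r_j=1-j/k$. Then $A\oplus\tilde C$ is within $2\epsilon$ of
$$A\oplus\bigoplus_{j=1}^k(r_jA\oplus r_jA')\cong\bigoplus_{j=1}^k(r_{j-1}A\oplus r_jA')\oplus0.$$
The right-hand side is within $1/k+2\epsilon$ of $\tilde C\oplus0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{matrices}}.
By Lemmas \ref{normal} and \ref{telescope}, there is $\epsilon_1>0$ with the following property. For every tuple $Y$ of commuting contractive matrices with $\|[Y_i^*,Y_j]\|\le\epsilon_1$, there are tuples of diagonal contractions $\Lambda',\Lambda$ such that $Y\oplus\Lambda'$ is within $\epsilon/4$ of a tuple unitarily equivalent to $\Lambda$. Let $\kappa\ge 1$ correspond to $\epsilon_1$ in Corollary \ref{uniform}.

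By Lemmas \ref{dilate} and \ref{telescope}, if $\delta$ is small enough there is a tuple $C$ of commuting contractive matrices such that $A\oplus C$ is within $\epsilon/(4\kappa^2)$ of a commuting tuple. Take $s$ and $Y=sCs^{-1}$ from Corollary \ref{uniform}. Conjugating by $1\oplus s$, we see that $A\oplus Y$ is within $\epsilon/4$ of a commuting tuple. The same then holds for $A\oplus Y\oplus\Lambda'$.

Hence $A\oplus\Lambda$ is within $\epsilon/2$ of a commuting tuple. Dividing that tuple by $1+\epsilon/2$ gives $B$. At each step the size of the matrices is multiplied by a factor depending only on $d$ and $\epsilon$.
\qed

\medskip

Ioana \cite{Ioana} and Roydor \cite{Roydor} recently proved that $C^*(\mathbb F_2\times\mathbb F_2)$ fails the local lifting property. Commutation relations which do not involve adjoints behave differently.

\begin{cor}
The universal unital $C^*$-algebra $\mathcal A$ of $d$ commuting contractions has the lifting property.
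\end{cor}

\begin{proof}
Write $\mathcal A=\mathcal E/I$ with $\mathcal E=C^*(\mathbb F_\infty)$. Since $\mathcal E$ has the lifting property \cite{Kirchberg}, it suffices to find a unital completely positive section of the quotient map.

Let $A_i$ be contractive lifts of the generators. Replacing $A_i$ by $(1-u)A_i$, with $u$ taken from a quasicentral approximate unit of $I$, makes the commutators as small as we wish. Lemma \ref{dilate} then gives a unital $*$-homomorphism $\pi:\mathcal A\to M_m(\mathcal E)$ and an isometry $W$. For every word $w$ of length $l$ in the generators and their adjoints,
$$\|W^*\pi(w)W-w(A)\|\le l\epsilon.$$
So the identity of $\mathcal A$ is a point-norm limit of maps having unital completely positive lifts. By \cite[Theorem 6]{Arveson}, it has such a lift itself.
\end{proof}

\end{document}
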